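\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{exs}[equation]{Examples}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\def\QQ{\mathbb{Q}}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\WW{\mathbb{W}}
\def\WP{\mathbb{WP}}
\def\HH{\mathbb{H}}
\def\IH{\mathrm{IH}}
\def\IC{\mathrm{IC}}
\def\co{\mathcal{O}}
\def\V{\mathcal{V}}
\def\K{\mathcal{K}}
\def\R{\mathcal{R}}
\def\M{\mathcal{M}}
\def\cp{\mathcal{P}}
\def\cq{\mathcal{Q}}
\def\pr{\mathrm{pr}}
\def\tr{\operatorname{tr}}

\begin{document}

\title{Bounding nodes on Calabi-Yau hypersurfaces by their defect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
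We bound the defect of a hypersurface from above by applying the Hodge-Riemann relations to the fiber square of a net of linear sections. As a consequence, the spectral bound on the number of nodes is not attained by a Calabi-Yau hypersurface in $\PP^{n+1}$ for any $n\geq3$. We also lower the bounds for the weighted Calabi-Yau threefolds of degrees $6$ and $10$ to $126$ and $162$.
\end{abstract}
\maketitle

\section*{Introduction}

Let $X$ be an $n$-dimensional hypersurface of degree $d$ in a weighted projective space, with isolated singularities, $\mu$ of which are nodes. Castor, Deng, Kerr and Pearlstein \cite[Thm.~3.6]{CDKP} bound $\mu$ by a Hodge number $A$ of a cyclic cover. In $\PP^{n+1}$ this is Varchenko's bound \cite{Va}. It is attained by Calabi-Yau hypersurfaces when $n\leq2$. For surfaces it has been improved by Miyaoka \cite{Mi} and by Jaffe and Ruberman \cite{JR}; see \cite{SLS} for the situation in higher dimension.

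In this note we improve the bound for Calabi-Yau hypersurfaces in $\PP^{n+1}$ for \emph{every} $n\geq3$, and for the weighted threefolds considered in \cite{CDKP}. A hypersurface with many nodes has a large defect: $\delta\geq\mu-A'$, where $A'$ is a Hodge number of a smoothing. This is classical (cf.~\cite{Cl,En}). Our main result (Thms.~\ref{B5} and \ref{C1}) is an inequality in the other direction,
\[
\frac1\delta+\frac1r\;\geq\;\frac{d^2}{2\mu},
\]
where $r$ is the Milnor number of the cone over a codimension-three linear section. In $\PP^{n+1}$ we have $r=(d-1)^{n-1}$, and the inequality holds for $n\geq2$, $d\geq3$ and $(n+1)d$ even. It is an equality for the Kummer quartic, the Barth sextic, the Segre cubic and the Burkhardt quartic.

It follows that $\mu<A$ for all Calabi-Yau hypersurfaces in $\PP^{n+1}$ with $n\geq3$ (Thm.~\ref{C4}). Here are some of the resulting bounds.\footnote{The value $137$ is printed for the weighted sextic in \cite[Ex.~3.10(i)]{CDKP}, but the coefficient in their theorem is $80+52=132$.}
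\begin{center}
\begin{tabular}{l|c|c}
 & bound in \cite{CDKP} & new bound\\ \hline
degree $6$ in $\WP[1{:}1{:}1{:}1{:}2]$ & $132$ & $126$\\
degree $10$ in $\WP[1{:}1{:}1{:}2{:}5]$, nodal & $168$ & $162$\\
degree $6$ in $\PP^5$ & $1506$ & $1492$\\
degree $7$ in $\PP^6$ & $20993$ & $20782$\\
degree $8$ in $\PP^7$ & $349840$ & $346309$
\end{tabular}
\end{center}
We do not determine the exact maxima; see Remark \ref{C7}.

In \S\ref{S1} we fiber $X$ over $\PP^2$ and interpret the defect as intersection cohomology of a VHS $V$. In \S\ref{S2} we form a Hodge class with coefficients in $V\otimes V$, and show that each node accounts for a definite part of its self-intersection. The applications are in \S\ref{S3}. The local terms are related to the height jumps studied by Brosnan and Pearlstein \cite{BP}. For elliptic threefolds, a quartic identity of a similar kind appears as an anomaly equation, which Park and Taylor \cite{PT} used to bound the number of $U(1)$ factors. Neither paper is used in the proofs.

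\subsection*{Notation}
Throughout, $\WW=\WP[e_0{:}\cdots{:}e_{n+1}]$ has finitely many singular points, $e_0=e_1=e_2=1$, and each $d_i=d/e_i$ is an integer $\geq2$. The hypersurface $X\subset\WW$ has isolated singularities and avoids $\mathrm{sing}(\WW)$. Its set of nodes is $\Sigma$, with $\mu=|\Sigma|>0$, and $H=c_1(\co(1))$. As in \cite{CDKP}, put $\Gamma_m=\sum_{j=1}^{m-1}[\frac jm]\in\mathbb Z[\QQ]$. We write $A'$ and $A$ for the coefficients of $[\frac{n+1}2]$ and $[\frac{n+1}2+\frac1d]$ in $\Gamma_{d_0}*\cdots*\Gamma_{d_{n+1}}$, and set
\[
r:=\prod_{i\geq3}(d_i-1).
\]
When $(n+1)d$ is even, the theorem of \cite{CDKP} says that $\mu\leq A$. Coefficients are rational, and intersection complexes begin in degree $0$.

\section{Defect and nets of sections}\label{S1}

In this section and the next, $n=2s+1\geq3$ is odd.

\subsection*{\S The defect}
We have $\IH^{n-1}(X)=H^{n-1}(X\setminus\mathrm{sing}\,X)\cong H_{n+1}(X)$. Call a class $\gamma$ in this group \emph{primitive} if $\int\gamma H^{s+1}=0$.

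For $x\in\Sigma$, let $Q_x$ be the exceptional quadric of the blow-up at $x$. Let $\rho_x\in H^{n-1}(Q_x)$ be the difference of its two rulings, so that $\rho_x^2=2(-1)^s$. The pullback of $\rho_x$ spans $H^{n-1}(L_x)$, where $L_x$ is the link. Define $q_x(\gamma)\in\QQ$ by $\gamma|_{L_x}=\frac12q_x(\gamma)\rho_x$. The vanishing sphere of a general hyperplane section passing near $x$ projects to $\pm\rho_x$, so the value of $\gamma$ on this sphere is $\pm q_x(\gamma)$.

\begin{defn}\label{A1}
Let $M\subseteq\IH^{n-1}(X)$ be the Hodge substructure of primitive classes which vanish on the links of all singular points outside $\Sigma$. The \emph{defect} of $\Sigma$ is $\delta:=\dim M$.
\end{defn}

\begin{lem}\label{A2}
We have $\delta\geq\mu-A'$.
\end{lem}
\begin{proof}
Let $X_t$ be a general smoothing. The map from $H^n_{\lim}(X_t)$ to the vanishing cohomology of the nodes is a morphism of MHS, and its target has type $(s+1,s+1)$. So its rank is at most $h^{s+1,s}(X_t)=A'$, as in \cite[(3.2)]{CDKP}. Hence the vanishing cycles of the nodes satisfy at least $\mu-A'$ independent relations.

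By the vanishing-cycle sequence, each relation is the boundary of a class in $H_{n+1}(X)$ whose boundary in the other Milnor fibers is zero. Since $H_n$ of a link injects into $H_n$ of the Milnor fiber, this class vanishes on the other links. Subtracting a multiple of $H^s$ puts it in $M$.
\end{proof}

\begin{lem}\label{A3}
For $\gamma,\gamma'\in M$,
\[
(-1)^s\int\gamma\gamma'H=\frac1d\sum_{x\in\Sigma}q_x(\gamma)q_x(\gamma').
\]
\end{lem}
\begin{proof}
Blow up $\Sigma$ to get $\iota\colon\widetilde X\hookrightarrow\widetilde\WW$, with exceptional divisors $E_x$. Then $[\widetilde X]=dH-2\sum E_x$. The class $\gamma$ lifts to a compactly supported class $\tilde\gamma$ on the smooth locus of $\widetilde X$ with $\tilde\gamma|_{Q_x}=\frac12q_x(\gamma)\rho_x$. Its pushforward $\iota_*\tilde\gamma$ is orthogonal to $H^{s+1}$ and to every $E_x^{s+1}$. These span $H^{n+1}(\widetilde\WW)$, so $\iota_*\tilde\gamma=0$. Therefore
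\[
0=\iota_*\tilde\gamma\cdot\iota_*\tilde\gamma'=d\int\gamma\gamma'H-2\sum_x\tfrac14q_x(\gamma)q_x(\gamma')\rho_x^2.\qedhere
\]
\end{proof}

The form in Lemma \ref{A3} is nondegenerate, since up to sign it polarizes $M$. So it is positive definite.

\subsection*{\S Nets}
Choose three independent forms of degree one, and let $Y\subset X$ be their common zero scheme. We impose four conditions, of which the first is:
\begin{itemize}
\item[(H1)] $Y$ is smooth of dimension $n-3$.
\end{itemize}
Blowing up $Y$ gives $\pi\colon X'\to B:=\PP^2$. Let $h$ be the class of a line in $B$. The fibers $X_b$ are linear sections of dimension $n-2$. They contain $Y$ as a smooth ample Cartier divisor, so their singularities are isolated.
\begin{itemize}
\item[(H2)] $\dim H^{n-1}(X_b)=1$ for all but finitely many $b$.
\item[(H3)] For each $x\in\Sigma$, with $b=\pi(x)$, either $X_b$ has a node at $x$ and is otherwise smooth, or $n=3$ and every singular point of $X$ on $X_b$ is a node.
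\end{itemize}

Let $V$ be the VHS formed by the groups $H^{n-2}(X_b)$ of the smooth fibers, and let $\V=\IC_B(V)$. Put $r_0=\mathrm{rk}\,V$, $M':=H^{n-3}_{\pr}(Y)(-1)$ and $r_1=\dim M'$. The affine part $X_b\setminus Y$ of a smooth fiber has the homotopy type of the Milnor fiber of the cone over $Y$. Its Gysin sequence thus gives
\begin{equation}\label{A4}
r_0+r_1=r.
\end{equation}

\begin{lem}\label{A5}
The complex $\R:=R\pi_*\IC_{X'}$ is the orthogonal sum of $\V[2-n]$ and $\bigoplus_{i=0}^{n-2}\QQ_B[-2i]$. Moreover
\[
P:=\IH^1(B,V)=\IH^{n-1}_{\pr}(X)\oplus M'.
\]
\end{lem}
\begin{proof}
The powers $H^i$ split off the constant summands, because the duality pairing is nondegenerate on them. Let $\R'$ be the orthogonal complement.

The links of $X$ are $(n-2)$-connected, so $\IC_{X'}$ differs from $\QQ_{X'}$ only by finitely many stalks in degree $n-1$. Each fiber has the cohomology of $\PP^{n-2}$ outside degrees $n-2$ and $n-1$. By (H2), the stalks of $\R'$ therefore lie in degree $n-2$, and in degree $n-1$ over finitely many points. As $\R'$ is self-dual, it equals $\V[2-n]$.

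So $P$ is the subspace of $\IH^{n-1}(X')$ orthogonal to all monomials in $H$ and $h$. The blow-up formula identifies this subspace as stated.
\end{proof}

Give $P$ the symmetric form $(\gamma,\gamma'):=(-1)^s\int\gamma\gamma'h$. On $M$ it is the form of Lemma \ref{A3}. It is nondegenerate on $M'$, and $M\perp M'$. The classes in $M'$ are supported over $Y$, so every $q_x$ vanishes on them. Our last condition is:
\begin{itemize}
\item[(H4)] $V$ is a nonzero irreducible $\QQ$-local system, and the action of $\mathrm{End}(V)$ on $P$ preserves $M$ and $M'$.
\end{itemize}
This holds in particular if $V$ is absolutely irreducible.

\section{The Hodge-Riemann relations on the fiber square}\label{S2}

Put $\K:=\V\otimes\V$. Then $\K[4-2n]$ is a summand of $\R\otimes\R$, from which $\K$ inherits a pairing. Over the smooth locus this is the intersection form of $X_b\times X_b$. Two classes $\gamma_1,\gamma_2\in P$ have a product $\gamma_1\otimes\gamma_2\in\HH^2(B,\K)$. The pairing on $\R$ sends $(\gamma_1,\gamma_3)$ to the multiple of $h$ with coefficient $\int\gamma_1\gamma_3h$. As $h^2=1$, we get
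\begin{equation}\label{B1}
(\gamma_1\otimes\gamma_2)\cdot(\gamma_3\otimes\gamma_4)=(\gamma_1,\gamma_3)(\gamma_2,\gamma_4).
\end{equation}

We use two facts from Saito's theory \cite[\S5.2 and Thm.~5.3.1]{Sa}. First, if $\M$ is a polarized Hodge module and $t$ is a function, then the primitive parts of the monodromy-graded pieces of $\psi_{t,1}\M$ are polarized. Second, the primitive parts of the perverse direct images of $\M$ under a projective morphism are polarized; for the map to a point, these are the Hodge-Riemann relations.

\begin{lem}\label{B2}
The pairing on $\K[2]$ factors through a morphism to a pure Hodge module
\[
\cp=\IC_B(V\otimes V)[2]\oplus\textstyle\bigoplus_b\cp_b
\]
which it polarizes. Here the $\cp_b$ are supported at finitely many points $b\in B$.
\end{lem}
\begin{proof}
The sheaves $\mathcal H^1\K$ and $\mathcal H^2\K$ have finite support, and the higher ones vanish. So $\K[2]$ lies in perverse degrees $\leq0$, and ${}^p\mathcal H^0(\K[2])$ has no nonzero quotient with strict support a curve. Let $\cp$ be the image of ${}^p\mathcal H^0(\K[2])$ in its dual. It remains to see that $\cp$ is pure and polarized, which is a local question.

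Locally, the diagonal of $B\times B$ is cut out by two coordinates $t_1,t_2$, and $\K[4]$ is the restriction to it of $\M=\V[2]\boxtimes\V[2]$. The specialization map $\M|_{t_1=0}[-1]\to\psi_{t_1,1}\M$ respects the pairings, and it lands in $\ker N$. The pairing on $\ker N$ factors through the primitive part $\M_1$ of the middle graded piece, which is polarized.

Repeating this with $\M_1$ and $t_2$ gives a morphism from $\K[2]$ to a polarized Hodge module $\M_2$, again respecting the pairings. A polarization restricts to a polarization on any subobject. Hence $\cp$ is the image of ${}^p\mathcal H^0(\K[2])$ in $\M_2$, and is polarized.
\end{proof}

A Hodge class $\xi\in\HH^2(B,\K)$ thus has components $\xi_{\IC}\in\IH^2(B,V\otimes V)$ and $\xi_b\in\cp_b$, with
\begin{equation}\label{B3}
\xi^2=\xi_{\IC}^2+\sum_b\xi_b^2.
\end{equation}
The signs are those of middle-dimensional Hodge classes on a variety of even dimension $2n-2$. So $\xi_b^2\geq0$, and Hodge classes in $\IH^2(B,V\otimes V)$ which are killed by $h$ have nonnegative square. At a node we can say more.

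\begin{lem}\label{B4}
Let $\xi=\sum\kappa_{ij}\gamma_i\otimes\gamma_j$ be a Hodge class, with $\gamma_i\in P$. Put $k_x=\sum\kappa_{ij}q_x(\gamma_i)q_x(\gamma_j)$. Then for every $b$,
\[
\xi_b^2\geq\frac12\sum_{x\in\Sigma\cap X_b}k_x^2.
\]
\end{lem}
\begin{proof}
We may assume that $X_b$ meets $\Sigma$. The argument takes place over a small ball $B_0$ about $b$, and uses only the germs of the $\gamma_i$.

\emph{Step 1: a fourfold.} Suppose first that $n=3$. By (H3), small resolutions of the nodes on $X_b$ give a smooth threefold $\hat X\to B_0$, with direct image $\R$. The central fiber is a curve, so after shrinking $B_0$ this map is projective. The exceptional curves $C_x$ have normal bundle $N=\co(-1)^{\oplus2}$, and $\gamma\cdot C_x=\pm q_x(\gamma)$.

Blow up the diagonal in $\hat X\times\hat X$, with exceptional divisor $D$. The difference $\pi(y)-\pi(y')$ defines a section of $\co(-D)^{\oplus2}$; let $Z$ be its zero locus. The map $d\pi$ vanishes identically on no curve in a fiber, so the fibers of $Z\to B_0$ have dimension $2$. Hence $Z$ is an irreducible fourfold, bimeromorphic to $\hat X\times_{B_0}\hat X$. It contains the proper transforms $S_x\cong\PP^1\times\PP^1$ of the surfaces $C_x\times C_x$, and these are disjoint.

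\emph{Step 2: $Z$ is smooth along $S_x$, and $S_x^2=2$.} The normal bundle of $S_x$ in the blow-up is the kernel of the difference map $N\boxplus N\to N|_{\mathrm{diag}}$. This kernel is $\co(-1,-1)^{\oplus4}$. Also $\co(-D)|_{S_x}=\co(-1,-1)$. So the differential of the equations of $Z$ along $S_x$ is a \emph{constant} matrix
\[
\co(-1,-1)^{\oplus4}\to\co(-1,-1)^{\oplus2}.
\]
At a point $(c,c')$ with $c\neq c'$, the planes $N_c$ and $N_{c'}$ are complementary in $T_x\WW\cong\CC^4$. There the matrix is $(v,v')\mapsto d\pi(v-v')$, which is onto because $\pi$ extends to a submersion on $\WW$ near $x$. It is therefore onto everywhere. So $Z$ is smooth along $S_x$, the normal bundle is $\co(-1,-1)^{\oplus2}$, and $S_x^2=2$.

\emph{Step 3: the inequality for $n=3$.} Let $\cq$ be the direct image of $\IC_Z[4]$ on $B_0$, and let $\cq_b$ be the summand of ${}^p\mathcal H^0\cq$ supported at $b$. Since $\dim Z_b=2$, the support conditions give $\HH^6(Z_b,\IC_Z)=0$. So ${}^p\mathcal H^2\cq$ has no summand supported at $b$, and $\cq_b$ is primitive. Its intersection form is thus positive definite on Hodge classes.

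Pullback gives a morphism $\K[2]\to\cq$ respecting the pairings, so $\xi_b^2$ may be computed in $\cq_b$. The classes $\xi$ and $[S_x]$ both come from ${}^p\tau_{\leq0}\cq$, on which the pairing factors through ${}^p\mathcal H^0\cq$. As $[S_x]$ is supported over $b$, its image there lies in $\cq_b$. These images are mutually orthogonal, have square $2$, and satisfy $\xi_b\cdot S_x=k_x$. Bessel's inequality now gives the claim.

\emph{Step 4: $n>3$.} By (H3) and the Morse lemma with parameters, $X$ is given near $x$ by $z_1^2+\cdots+z_{n-1}^2=t_1t_2$, where $t_1,t_2$ are coordinates on $B_0$. The monodromy of $V$ about either axis is the Picard-Lefschetz transvection in a single vanishing cycle $\nu$, which is nonzero by (H2). So $V$ is locally the orthogonal sum of a constant system and a system of rank two. The constant summand contributes nothing to $\cp_b$.

Up to the sign of its form, the rank-two system, together with $\nu$, is that of the curves $v^2=u^3+u^2+t_1t_2$. In both cases $\pm q_x$ is evaluation on a path joining the two axes inside a nearby line, with coefficient $\nu$. Indeed, the two thimbles over such a path form the vanishing sphere of a hyperplane section. These data determine the form on $\cp_b$ up to sign, and the sign is fixed by Lemma \ref{B2}. So the claim follows from Step 3.
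\end{proof}

\begin{thm}\label{B5}
Let $n\geq3$ be odd, and suppose that $X$ has a net satisfying \textup{(H1)--(H4)}. If $\delta>0$, then
\[
\frac1\delta+\frac1r\geq\frac{d^2}{2\mu}.
\]
\end{thm}
\begin{proof}
Let $\kappa$ be the endomorphism of $M\oplus M'$ which is $1$ on $M$ and $-\delta/r$ on $M'$. Using the form $(\ ,\ )$, view $\kappa$ as a Hodge tensor in $P\otimes P$, and let $\xi\in\HH^2(B,\K)$ be its image. By \eqref{B1} and \eqref{A4},
\[
\xi^2=\tr\kappa^2=\delta+\frac{\delta^2r_1}{r^2},\qquad\tr\kappa=\frac{\delta r_0}{r}.
\]

Identify $\IH^0(B,V\otimes V)$ with $\mathrm{End}(V)$. The identity corresponds to the K\"unneth component $\omega$ of the diagonal of $X_b\times X_b$. Since $n-2$ is odd, $\omega^2=-r_0$. Restricting to a general line, we find
\[
\xi_{\IC}\cdot h\varphi=\pm\tr(\kappa\varphi),\qquad h\omega\cdot h\varphi=\pm\tr(\varphi|_V)
\]
for $\varphi\in\mathrm{End}(V)$, with signs independent of $\varphi$. By (H4), $\mathrm{End}(V)$ is a division algebra, and $M$, $M'$ and a fiber of $V$ are free modules over it. Therefore $\tr(\kappa\varphi)=\frac{\tr\kappa}{r_0}\tr(\varphi|_V)$.

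It follows that, for one choice of sign, the Hodge class $\xi_{\IC}\pm\frac{\tr\kappa}{r_0}h\omega$ is killed by $h$. It is orthogonal to $h\omega$ and has nonnegative square, so
\[
\xi_{\IC}^2\geq-\frac{(\tr\kappa)^2}{r_0}=-\frac{\delta^2r_0}{r^2}.
\]

Finally, $k_x=\sum_iq_x(\gamma_i)^2$ for an orthonormal basis $\{\gamma_i\}$ of $M_{\mathbb R}$. Lemma \ref{A3} gives $\sum_xk_x=d\delta$. Combining \eqref{B3}, Lemma \ref{B4} and Cauchy-Schwarz,
\[
\delta+\frac{\delta^2}{r}\;\geq\;\sum_b\xi_b^2\;\geq\;\frac12\sum_{x\in\Sigma}k_x^2\;\geq\;\frac{d^2\delta^2}{2\mu}.\qedhere
\]
\end{proof}

\section{Bounding nodes on Calabi-Yau hypersurfaces}\label{S3}

We now allow $n$ to be even. In that case $\delta$ denotes the defect of the double cover of $\WW$ branched along $X$.

\begin{thm}\label{C1}
Let $X$ be one of the following:
\begin{itemize}
\item[(i)] a hypersurface of degree $d\geq3$ in $\PP^{n+1}$, with $n\geq2$ and $(n+1)d$ even;
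\item[(ii)] a hypersurface of degree $6$ in $\WP[1{:}1{:}1{:}1{:}2]$;
\item[(iii)] a hypersurface of degree $10$ in $\WP[1{:}1{:}1{:}2{:}5]$ whose only singularities are nodes.
\end{itemize}
Then the inequality of Theorem \ref{B5} holds if $\delta>0$. In particular, if $\mu>A'$, then
\begin{equation}\label{C2}
(\mu-A')(rd^2-2\mu)\leq2r\mu.
\end{equation}
\end{thm}
\begin{proof}
By Lemma \ref{A2} and Theorem \ref{B5}, it suffices to find a net satisfying (H1)--(H4).

(i) If $n$ is even, replace $X$ by its double cover in $\WP[1{:}\cdots{:}1{:}\frac d2]$. This changes none of $\mu$, $A'$ and $r$. In either case take a general net of hyperplanes of $\PP^{n+1}$. Then (H1) and (H3) follow from Bertini's theorem.

A general line in $B$ gives a Lefschetz pencil on a smooth hyperplane section. Its vanishing cycles span $V\neq0$. They are conjugate up to sign, because the dual of a smooth hypersurface is irreducible. So they are nonzero, which gives (H2), and $V$ is absolutely irreducible (cf.~\cite[Ch.~3]{Vo}).

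(ii) Here $X$ is a triple cover $p\colon X\to\PP^3$. Take the net of planes through a general point, so that (H1) holds. A singular point of $X$ is a multiple root of the defining cubic, so each fiber of $p$ contains at most one. This gives (H3).

The preimage $S$ of a general plane $\Pi$ is a smooth surface with $K_S=H$. If the preimage of a line in $\Pi$ is not integral, it contains a rational curve of degree one. There are only finitely many such curves on $S$. A general pencil avoids them, which gives (H2).

The monodromy group of $p$ is $\mathfrak S_3$. Otherwise an automorphism of order $3$ would fix a node and act on its Zariski tangent space with eigenvalues $(1,1,1,\zeta_3^{\pm1})$, and no nondegenerate quadratic form is semi-invariant for this action. Hence $p_*\CC_S[2]$ is the sum of a constant sheaf and a simple perverse sheaf. The Radon transform is an equivalence on perverse sheaves modulo constant ones \cite{Br}. So the semisimple local system $V_\CC$ on the dual plane of $\Pi$ is irreducible up to constant summands, and there are none of these since $H^1(S)=0$. It remains irreducible on a general line, and (H4) follows.

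(iii) Write $X$ as $y^2=f(z)$, where $f$ is a monic quintic whose coefficients are forms on $\PP^2$. Then $Y$ is one reduced point, and all fibers are irreducible. So (H1)--(H3) hold.

The surface $f=0$ has isolated singularities and is thus irreducible. So the monodromy on the roots of $f$ contains a $5$-cycle. This acts irreducibly on $H^1(X_b,\mathbb F_2)\cong\mathbb F_2^4$, and hence $V$ is irreducible over $\QQ$. As $M'=0$ and $M=P$, (H4) holds.
\end{proof}

The difference of the two sides of \eqref{C2} is concave in $\mu$, and negative at $\mu=A'$. When $A>A'$, it is positive at $\mu=A$ exactly when
\begin{equation}\label{C3}
\vartheta:=\frac{2A}{d^2(A-A')}+\frac{2A}{d^2r}<1.
\end{equation}
In that case $\mu$ is at most the smaller root of this quadratic, which lies strictly between $A'$ and $A$.

\begin{thm}\label{C4}
Let $X\subset\PP^{n+1}$ be a Calabi-Yau hypersurface \textup{(}$d=n+2$\textup{)} with isolated singularities, where $n\geq3$. Then $\vartheta<1$, and so $\mu<A$. Moreover $\mu\leq\bigl(1-\frac{4-o(1)}{n^2}\bigr)A$ as $n\to\infty$.
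\end{thm}
\begin{proof}
The numbers $A'$ and $A$ are the coefficients of $t^k$ and $t^{k+1}$ in $(1+t+\cdots+t^{d-2})^d$, where $k=\frac12d(d-3)$. For $n\leq8$ we have:
\begin{center}
\begin{tabular}{c|r|r|r|c}
$n$ & $A'$ & $A$ & $r$ & $\vartheta<$\\ \hline
3 & 101 & 135 & 16 & 0.993\\
4 & 1246 & 1506 & 125 & 0.992\\
5 & 18327 & 20993 & 1296 & 0.983\\
6 & 315918 & 349840 & 16807 & 0.973\\
7 & 6262237 & 6780735 & 262144 & 0.962\\
8 & 140543458 & 149803270 & 4782969 & 0.951
\end{tabular}
\end{center}

Now let $m=n+1\geq10$. Put $\phi(u)=\frac{\sin mu}{m\sin u}$ and $\lambda=\frac{m^2-1}6$. Fourier inversion gives
\begin{align*}
A&=\frac{m^{m+1}}\pi\int_{-\pi/2}^{\pi/2}\phi^{m+1}\cos((m-1)u)\,du,\\
A-A'&=\frac{2m^{m+2}}\pi\int_{-\pi/2}^{\pi/2}\phi^{m+2}\sin^2u\,du.
\end{align*}
For $\frac\pi m\leq|u|\leq\frac\pi2$ we have $|\phi|\leq\frac\pi{2m|u|}$ and $|\phi\sin u|\leq\frac1m$. So this range contributes at most $2^{-m}m^{m-1}$ to $A$, and at most $2^{2-m}m^{m-1}/(m-1)$ to $A-A'$, in absolute value.

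For $|u|\leq\frac\pi m$ we have $\max(0,1-\lambda u^2)\leq\phi\leq e^{-\lambda u^2}$ and $\cos((m-1)u)\leq e^{-(m-1)^2u^2/2}$. Since $(m+1)\lambda+\frac12(m-1)^2\geq\frac16m^2(m+3.3)$, the Gaussian integral gives
\[
A\leq1.001\,m^m\sqrt{\frac6{\pi(m+3.3)}}.
\]

For the lower bound, use $\sin^2u\geq u^2(1-\lambda u^2)^{1/(3\lambda)}$ on $|u|\leq\lambda^{-1/2}$. With $a=m+2+\frac1{3\lambda}$, Euler's beta integral gives
\[
\int_{-1}^1v^2(1-v^2)^a\,dv\geq\frac{\sqrt\pi}{2(a+\frac32)\sqrt{a+1}}\geq\frac{\sqrt\pi}{2(m+3.4)^{3/2}}.
\]
Replacing $\lambda^{-3/2}$ by the smaller number $(6/m^2)^{3/2}$ absorbs the contribution of $|u|\geq\frac\pi m$. We obtain
\[
A-A'\geq\frac{6\,m^{m-1}}{m+3.4}\sqrt{\frac6{\pi(m+3.4)}}.
\]

As $d=m+1$ and $r=m^{m-2}$, these estimates yield
\[
\vartheta\leq1.001\,\frac{m(m+3.5)}{3(m+1)^2}+2.002\,\frac{m^2}{(m+1)^2}\sqrt{\frac6{\pi(m+3.3)}}.
\]
Both terms decrease for $m\geq10$. At $m=10$ they are less than $0.3723$ and $0.6271$. So $\vartheta<1$.

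As $n\to\infty$, the same estimates hold with $1+o(1)$ in place of $1.001$. They give $A-A'\geq(6-o(1))A/n^2$ and $A=o(rd^2)$. By \eqref{C2}, $\mu-A'\leq(2+o(1))A/n^2$, which proves the last assertion.
\end{proof}

Solving \eqref{C2} for $n=4,5,6$ gives the bounds $1492$, $20782$ and $346309$ of the Introduction.

\begin{cor}\label{C5}
A sextic in $\WP[1{:}1{:}1{:}1{:}2]$ with isolated singularities has at most $126$ nodes. A nodal hypersurface of degree $10$ in $\WP[1{:}1{:}1{:}2{:}5]$ has at most $162$ nodes. \textup{(}Both are assumed to avoid the singular points of the ambient space.\textup{)}
\end{cor}
\begin{proof}
For the sextic, $(A',A,r)=(103,132,10)$, and \eqref{C2} reads $(\mu-103)(180-\mu)\leq10\mu$. This fails for $127\leq\mu\leq132$. In degree $10$, $(A',A,r)=(145,169,4)$, and \eqref{C2} reads $(\mu-145)(200-\mu)\leq4\mu$. This fails for $163\leq\mu\leq169$.
\end{proof}

\begin{exs}\label{C6}
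(i) Equality holds in \eqref{C2} for the Kummer quartic, the Barth sextic \cite{Ba}, the Segre cubic and the Burkhardt quartic. For these, $(\mu,A',r)$ is $(16,10,3)$, $(65,52,5)$, $(10,5,4)$ and $(45,30,9)$. In particular, \eqref{C2} recovers the theorem of \cite{JR} that a sextic surface has at most $65$ nodes, without coding theory.

(ii) For threefolds in $\PP^4$, put $m=d-1$. Then
\[
A=\tfrac1{24}m(m+1)(11m^2-5m+6),\qquad A-A'=\tfrac12m(m^2+1),
\]
and \eqref{C3} reduces to $(m-1)(m-2)(m-3)>0$. So Varchenko's bound is not attained for any $d\geq5$. For $d=5,6,7$, the bounds $135$, $320$, $651$ become $132$, $310$, $630$.

(iii) The remaining Calabi-Yau threefold of \cite[Ex.~3.10]{CDKP} is the double cover of $\PP^3$ branched along an octic. Here $(A',A,r)=(149,180,7)$, and \eqref{C2} gives $\mu\leq172$.
\end{exs}

\begin{rem}\label{C7}
We do not claim that the new bounds are attained. In degree $10$ the maximum lies between $150$ and $162$. Indeed, the equation of Barth's $345$-nodal surface \cite{Ba} is even in its last variable $w$ and contains $w^{10}$, and the plane $w=0$ cuts it in ten distinct lines. Its quotient by $w\mapsto-w$ is therefore a nodal surface in $\WP[1{:}1{:}1{:}2]$ with at least $\frac12(345-45)$ nodes, and we may take the double cover.

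The method also does not decide all cases in which Varchenko's bound is attained. It requires $(n+1)d$ to be even, and \eqref{C3} can fail in the Fano range, as it does for quartic fourfolds. For weights other than those treated above, Theorem \ref{B5} applies only once (H1)--(H4) have been checked.
\end{rem}

\end{document}
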